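\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Observation}[Theorem]{Observation}
{\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\fw}{\mathfrak{w}}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Sym}{Sym}

\title{Ax--Schanuel for Arbitrary Algebraic Differential Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

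\begin{document}
\maketitle

\begin{abstract}
An Ax--Schanuel theorem is proved for all differentially algebraic functions of one variable, and for products of arbitrary algebraic foliations. No Galois-theoretic hypothesis is made. Each equation determines a semi-abelian variety and finitely many fields, called its bases. An unexpected algebraic relation between solutions, taken at any holomorphic arguments, forces either a group relation in the semi-abelian varieties or the equality of bases of two of the equations. Consequently a function has an addition theorem, in a wide sense, exactly when its equation has an abelian integral as first integral. The data are computed for linear equations, first order equations and Painlev\'e equations.
\end{abstract}

\noindent{\it 2020 Mathematics Subject Classification:} 12H05; 34M15; 34M55; 32M25; 11J81

\section{Introduction}

Theorems of Ax--Schanuel type have been proved for one class of functions after another: the exponential function \cite{Ax}, elliptic functions \cite{BK}, the modular function \cite{PT}, Fuchsian functions \cite{BCFN}. In each case the differential equation is a flat connection for an algebraic group. A typical nonlinear equation is not of this kind, and neither is a typical Painlev\'e equation. Our starting point is \cite{APT}, where the solutions of the degenerate fifth Painlev\'e equation ${\rm degP}_{\rm V}$ appear as leaves of a foliation on a moduli space, and where B\"acklund transformations are computed. Such a transformation is an algebraic relation between two solutions. Here we study relations between any number of solutions, taken at arbitrary arguments, for all algebraic differential equations at once.

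A meromorphic function $f(t)$ is {\it differentially algebraic of order $q$} if $\C(t,f,f',\dots)$ has finite transcendence degree $q$ over $\C(t)$. This field is the function field of a variety $X$ of dimension $q+1$, and we write $F$ for its algebraic closure. The derivation defines a foliation of $X$ by curves, with the graph of $f$ as a Zariski dense leaf. The $1$-forms vanishing on the leaves make up an $F$-vector space $N$ of dimension $q$. They can be differentiated along the leaves. In Section~\ref{s2} we embed $N$ in a module $Q$, in general of infinite dimension, whose elements can be differentiated in every direction.

Two finite sets of data are read off from $Q$ in Section~\ref{s3}. Its unipotent part yields a semi-abelian variety $A$ and a point $a\in A(F)$ which lies in no constant translate of a proper algebraic subgroup. The rest of $Q$ yields finitely many algebraically closed subfields $B\neq\C$ of $F$, the {\it bases} of $f$. For $f=e^t$ one has $A=\mathbb{G}_m$, $a=e^t$ and there is no base. For the modular function $j$ one has $A=0$ and the only base is the algebraic closure of $\C(j)$. For a first Painlev\'e transcendent one has $A=0$ and the only base is $F$.

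Let $f_1,\dots,f_n$ be differentially algebraic of orders $q_1,\dots,q_n$. Let $t_1,\dots,t_n$ be nonconstant holomorphic functions on a connected complex manifold, with values in the domains of the $f_i$. {\it We prove that the inequality
\begin{gather}\label{AS}
\trdeg_{\C}\C\big(t_i,f_i(t_i),f_i'(t_i),\dots\ ;\ 1\leq i\leq n\big)\ \geq\ q_1+\dots+q_n+\rank(dt_1,\dots,dt_n)
\end{gather}
holds unless one of the following occurs:
\begin{enumerate}\itemsep=0pt
\item[{\rm (A)}] the point $(a_1(t_1),\dots,a_n(t_n))$ stays in a translate of a proper algebraic subgroup of $A_1\times\dots\times A_n$;
\item[{\rm (B)}] for some $i\neq j$, a base of $f_i$ evaluated at $t_i$ equals a base of $f_j$ evaluated at $t_j$.
\end{enumerate}}
\noindent Case (A) generalizes the linear relations in the theorem of Ax, and (B) generalizes the modular relations for $j$. Theorem~\ref{main} is more precise in case (B), and it allows leaves of any dimension.

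Three consequences are drawn. A function $f$ violates \eqref{AS} at pairwise independent arguments if and only if $N$ contains a nonzero closed form (Corollary~\ref{addition}). For a given system of polynomial relations, finitely many subgroups and correspondences of bounded degree suffice (Corollary~\ref{uniform}). Composition and implicit functions cannot produce a first Painlev\'e transcendent from solutions of linear and first order equations (Corollary~\ref{implicit} and Section~\ref{s53}).

The theorem does not list the correspondences (B) for a given pair of equations. For Painlev\'e equations this includes the problem of finding all B\"acklund transformations. Further, for leaves of dimension $>1$ we assume that the image in each single factor is Zariski dense. For functions of one variable this is automatic.

Closest to the present text is the work of Bl\'azquez-Sanz, Casale, Freitag and Nagloo \cite{BCFN} on principal connections. From it we take the use of the Maurer--Cartan equation, and from \cite{Ax} the remark that linear relations between invariant forms have constant coefficients. A recent application of \cite{BCFN} to Bessel functions is \cite{BKKP}, and period maps are treated in \cite{BT}. The module $Q$ is an algebraic counterpart of the Lie algebras in the nonlinear Galois theories of Malgrange \cite{Ma} and Umemura \cite{Um}; these theories are used only in Section~\ref{s53}. Relations between solutions at one common argument are studied in \cite{EN,FN,NP,Ni} for Painlev\'e equations and in \cite{FJM} for general equations. Finally, \cite{As} derives model-theoretic properties of an equation from an inequality like \eqref{AS}.

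\section{The connection $Q$ of a foliation}\label{s2}

\subsection{Definition of $N$}

All rings are $\C$-algebras and $\Omega_R$ is the module of K\"ahler differentials of $R$ over $\C$. For a derivation $D$ we write $\iota_D$ for the contraction and $\cL_D=d\iota_D+\iota_Dd$ for the Lie derivative. A {\it connection} over $R$ is an $R$-module $M$, not necessarily finitely generated, with a flat $\nabla\colon M\to\Omega_R\otimes M$. It is {\it trivial} if it is spanned by its horizontal elements. The following standard fact is proved by differentiating a shortest linear combination with one coefficient equal to $1$.
\begin{itemize}
\item[$(*)$] Let a set of derivations of a field $L$, with field of constants $C$, act on an $L$-vector space $M$ by operators satisfying the Leibniz rule. Let $M_0$ be their common kernel. Then $L\otimes_CM_0\to M$ is injective, and every stable subspace of $L\otimes_CM_0$ is spanned by elements of $M_0$.
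\end{itemize}

Let $\cF$ be an algebraic foliation of dimension $m$ and codimension $q$ on an irreducible complex variety $X$. We assume that every rational first integral is constant, which holds if some leaf is Zariski dense. Let $F$ be an algebraic closure of $\C(X)$. Choose $x_1,\dots,x_m\in\C(X)$ which are independent on the leaves. Then $\cF$ is spanned by commuting derivations $\partial_1,\dots,\partial_m$ with $\partial_kx_l=\delta_{kl}$, and their field of constants in $F$ is $\C$. The term {\it differential module} refers to these $m$ derivations only, whereas a connection involves all derivations.

For a differential $F$-algebra $R$ put
\begin{gather*}
N(R)=\{\eta\in\Omega_R\mid \eta(\partial_k)=0\text{ for all }k\},\qquad\text{so that}\qquad \Omega_R=N(R)\oplus\bigoplus_kR\,dx_k .
\end{gather*}
The operators $\cL_{\partial_k}$ preserve $N(R)$. An element of $N(R)$ killed by all of them is called {\it invariant}. In particular $N:=N(F)$ is a differential module of dimension $q$. It is dual to the linearized equation of $\cF$.

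\subsection{Choosing Picard--Vessiot rings}

We use \cite[Chapters 1, 2 and Appendix D]{PS}. A Picard--Vessiot ring over $F$ has constants $\C$ and is the coordinate ring of a torsor under its Galois group. Since $F$ is algebraically closed, the group is connected and the torsor is trivial.

Define Picard--Vessiot rings $F=R_0\subset R_1\subset\cdots$ over $F$, with groups $G_r$, as follows. By descent along the torsor, $P_r:=N(R_r)^{G_r}$ is a differential module of finite dimension over $F$ and $N(R_r)=R_r\otimes_FP_r$. Let $R_{r+1}$ be the Picard--Vessiot ring of $P_r$. It contains $R_r$ because $P_{r-1}\subset P_r$.

Put $R=\bigcup R_r$, $P=\bigcup P_r$ and $G=\varprojlim G_r$. Let $\fc$ be the $\C$-vector space of invariant forms in $N(R)$. Every $P_r$ has a full set of solutions over $R$, and so
\begin{gather}\label{NR}
N(R)=R\otimes_FP=R\otimes_{\C}\fc .
\end{gather}
Note that $R$ has countable dimension over $F$.

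The Lie algebra of $G$ acts on $R$ by $F$-linear derivations commuting with the $\partial_k$. A form in $\Omega_R$ which is fixed by $G$ and vanishes on $\Lie G$ belongs to $\Omega_F$. For $\xi\in\Lie G$ and $\eta\in\fc$ the element $\eta(\xi)$ is killed by the $\partial_k$. Hence
\begin{gather}\label{xi}
\eta(\xi)\in\C,\qquad \cL_\xi\eta=\iota_\xi d\eta .
\end{gather}

\subsection{Computation of the connection}\label{s23}

Let $(\eta_a)$ be a basis of $\fc$. Together with the $dx_k$ it is a basis of $\Omega_R$. The $2$-form $d\eta_c$ is killed by all $\iota_{\partial_k}$ and all $\cL_{\partial_k}$. Therefore it is a finite sum
\begin{gather*}
d\eta_c=\tfrac12\sum_{a,b}\gamma^c_{ab}\,\eta_a\wedge\eta_b\qquad\text{with}\quad\gamma^c_{ab}=-\gamma^c_{ba}\in\C .
\end{gather*}
We define $\nabla$ on $R\otimes\fc$ by reading $d\eta_c$ as an alternating tensor:
\begin{gather}\label{nabla}
\nabla\eta_c=\sum_b\omega_{cb}\otimes\eta_b,\qquad \omega_{cb}=\sum_a\gamma^c_{ab}\eta_a .
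\end{gather}
In other words, $\nabla_D\eta=\iota_Dd\eta$ for $\eta\in\fc$. Contracting the identity $0=d^2\eta_c=\sum_ed\omega_{ce}\wedge\eta_e$ with the functional dual to $\eta_b$ gives $d\omega_{cb}=\sum_e\omega_{ce}\wedge\omega_{eb}$. Thus {\it $\nabla$ is flat}. Moreover $\nabla_{\partial_k}=\cL_{\partial_k}$.

\begin{Observation}\label{descent}
One has $\nabla P\subset\Omega_F\otimes P$. The map $V\mapsto\fc(V):=\fc\cap RV$ is a bijection from the subconnections of $P$ to the subspaces $\fv\subset\fc$ with $d\fv\subset\Lambda^2\fv$, and $RV=R\otimes\fc(V)$.
\end{Observation}

\begin{proof}
The group $G$ preserves $\fc$ and commutes with $d$, so it commutes with $\nabla$. By \eqref{xi} one has $\nabla_\xi=\cL_\xi$ for $\xi\in\Lie G$, and this is zero on $P$. The entries of the matrix of $\nabla$ on a basis of $P$ are therefore fixed by $G$ and vanish on $\Lie G$. So they lie in $\Omega_F$.

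By Picard--Vessiot theory, the rule $RV=R\otimes\fv$ matches the differential submodules $V$ of $P$ with the $G$-stable subspaces $\fv$ of $\fc$. Here $V$ is stable under $\nabla$ if and only if $d\fv\subset\fc\otimes\fv$. By antisymmetry this means $d\fv\subset\Lambda^2\fv$. Any subspace with this property is $G$-stable, by \eqref{xi} and because $G$ is connected.
\end{proof}

{\it We define $Q$ as the subconnection of $P$ generated by $N=P_0$.} It is a finitely generated module over the Noetherian ring of differential operators of $F$ over $\C$. Hence its subconnections satisfy the ascending chain condition. A horizontal element of $Q$ is killed by the $\cL_{\partial_k}$, so it lies in $\fc$, and by \eqref{nabla} it is a closed form. Conversely, every closed form in $Q$ is invariant and horizontal.

For $\fv$ as in Observation~\ref{descent}, the dual $\fv^*$ is a Lie algebra with $[x,y](\eta)=-d\eta(x,y)$. By \eqref{xi}, evaluation of forms is a homomorphism $\Lie G\to\fv^*$.

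\section{The bases and the semi-abelian variety $A$}\label{s3}

\subsection{The field of definition of a connection}

Let $L$ be an algebraically closed field of infinite transcendence degree over $\C$. In this section a {\it subfield} is algebraically closed and of finite transcendence degree over $\C$. For a connection $M$ over $L$ and a subfield $E$, let $M^E$ be the common kernel of the $\nabla_D$ with $D\in\Der(L/E)$. We say that $M$ is {\it defined over $E$} if $M^E$ spans $M$.

In that case $M=L\otimes_EM^E$ by $(*)$. If a derivation $D'$ of $L$ preserves $E$, then $[D,D']$ kills $E$ for all $D\in\Der(L/E)$. By flatness $\nabla_{D'}$ then preserves $M^E$. It follows that $M^E$ is a connection over $E$. By $(*)$ again, {\it all subconnections and quotients of $M$ are defined over $E$}.

\begin{Observation}\label{intersection}
If $M$ is defined over $E_1$ and over $E_2$, then it is defined over $E=E_1\cap E_2$.
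\end{Observation}

\begin{proof}
We first reduce to independent fields, by a familiar argument on automorphism groups (compare \cite{Ro}). An automorphism $\sigma$ of $L$ over $E_i$ induces a semilinear automorphism of $M=L\otimes M^{E_i}$ which commutes with $\nabla$. So $\sigma$ permutes the fields of definition of $M$. Let $\Gamma$ be the group generated by ${\rm Aut}(L/E_1)$ and ${\rm Aut}(L/E_2)$. Every field $E'$ in the orbit $\Gamma E_1$ contains $E$ and is a field of definition.

Choose $E'\in\Gamma E_1$ and $i\in\{1,2\}$ with $d=\trdeg(E'E_i/E_i)$ maximal. After moving $E'$ by an element of ${\rm Aut}(L/E_i)$, it is independent of $E_1E_2$ over $E_i$. By maximality $E'$ then has the same transcendence degree $d$ over $E_1$, over $E_2$ and over $E_1E_2$. Let $b$ be a transcendence basis of $E'$ over $\C$. The locus of $b$ over the algebraic closure of $E_1E_2$ is therefore defined over $E_1$ and over $E_2$. A variety has a smallest field of definition, so this locus is defined over $E$. Hence $E'$ and $E_1$ are linearly disjoint over $E$.

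Now we specialize $E'$. Let $(e_a)$ be a basis of $M^{E_1}$ and let $e$ be one of its members. Write
\begin{gather*}
e=\sum_kh_km_k,\qquad m_k=\sum_ag_{ka}e_a,
\end{gather*}
with linearly independent $m_k\in M^{E'}$. Every derivation killing $E_1$ and $E'$ kills the $h_k$ and $g_{ka}$, so these are algebraic over $E_1E'$. They lie in a ring $S'\subset L$ which is \'etale over $E_1\otimes_ES$, for some finitely generated $E$-algebra $S\subset E'$. The image of $\Spec S'$ is open, so it contains a point coming from an $E$-point of $S$. Since $E_1$ is algebraically closed, this gives an $E_1$-algebra homomorphism $\varphi\colon S'\to E_1$ with $\varphi(S)=E$.

Any $D\in\Der(E_1/E)$ extends to a derivation of $L$ killing $E'$, and this extension preserves $S'$. The derivations $\varphi D$ and $D\varphi$ agree on $E_1\otimes S$, hence on $S'$. The equation $\nabla_Dm_k=0$ is a linear system in the $g_{ka}$ and $Dg_{ka}$ with coefficients in $E_1$. So it also holds for $m_k'=\sum_a\varphi(g_{ka})e_a$. Thus $m_k'\in M^E$, and $e=\sum_k\varphi(h_k)m_k'$.
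\end{proof}

Consequently a connection $M$ which is defined over some subfield has a {\it smallest field of definition} $B(M)$. It depends only on the isomorphism class of $M$, and $B(M)=\C$ means that $M$ is trivial. For a connection $V$ over $F$ we put $B(V)=B(L\otimes_FV)\subset F$. This does not depend on the choice of $L\supset F$, since for $E\subset F$ the space $(L\otimes V)^E$ is the kernel of $\Der(F/E)$ on $V$.

\subsection{The bases}

A connection over a field is {\it unipotent} if it has finite dimension and is an iterated extension of trivial ones. Let $M^u$ be the sum of the unipotent subconnections of $M$, and put $\overline M=M/M^u$. If the class of $m$ in $\overline M$ is horizontal, then $\nabla m$ involves only finitely many elements of $M^u$, and so $m\in M^u$. Thus {\it $\overline M$ has no nonzero horizontal element}. The formation of $M^u$ commutes with the extension from $F$ to $L$.

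Call a nonzero connection $V$ {\it pure} if $B(V')=B(V)$ for all nonzero subconnections $V'$. Every nonzero connection defined over a subfield contains a pure one: take $V'$ with $B(V')$ of least transcendence degree. {\it The bases of $\cF$ are the fields $B(V)\subset F$, where $V$ runs through the pure subconnections of $\overline Q$.} No base equals $\C$.

\begin{Observation}\label{two}
Let $M_1,\dots,M_n$ be subconnections of $M$ whose sum is not direct. Then two of them contain isomorphic nonzero subconnections.
\end{Observation}

Indeed, among the nonzero subconnections of the kernel of $\bigoplus M_i\to M$ take one with the fewest nonzero projections. Each nonzero projection is injective, since otherwise its kernel would be a better choice. At least two projections are nonzero.

In particular, pure subconnections of $\overline Q$ with distinct fields of definition form a direct sum. By the ascending chain condition, {\it $\cF$ has only finitely many bases}.

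\subsection{The semi-abelian variety}

Let $W$ be the subconnection of $Q$ generated by $N\cap Q^u$. It is unipotent. Let $H$ be its space of horizontal elements. This is a finite-dimensional space of closed forms in $\Omega_R$.

\begin{Observation}\label{closed}
Every $\omega\in H$ can be written as $\beta+dv$ with $\beta\in\Omega_F$ closed and $v\in R$. Moreover $H\neq0$ if and only if $N$ contains a nonzero closed form.
\end{Observation}

\begin{proof}
Put $\fw=\fc(W)$ and let $G'$ be the kernel of the action of $G$ on $\fw$. Then $G/G'$ is a unipotent algebraic group. Let $\fv\subset\fw$ consist of the forms vanishing on $\Lie G'$. By \eqref{xi} one has $\iota_\xi d\eta=0$ for $\xi\in\Lie G'$ and $\eta\in\fw$. Hence $d\fw\subset\Lambda^2\fv$. So $\fv$ belongs to a subconnection of $W$. This subconnection contains $N\cap Q^u$, because the elements of $N$ vanish on $\Lie G$. Therefore $\fv=\fw$.

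For $\omega\in H$ the map $\xi\mapsto\omega(\xi)$ thus factors through $\Lie(G/G')$. It kills commutators, since $\omega$ is closed. As $G/G'$ is unipotent, it is the differential of a homomorphism $\chi\colon G\to\mathbb{G}_a$. The torsors $\Spec R_r$ are trivial, so there is $v\in R$ with $g(v)=v+\chi(g)$ for all $g\in G$. The form $\beta=\omega-dv$ is fixed by $G$ and vanishes on $\Lie G$. Hence $\beta\in\Omega_F$.

A closed form in $N$ is horizontal and lies in $H$. Conversely, suppose that $W\neq0$. Choose a flag $(W_k)$ of $W$ with trivial quotients. Then $d\fc(W_k)\subset\Lambda^2\fc(W_{k-1})$, so the Lie algebra $\fw^*$ is nilpotent. The image of $\Lie G$ in $\fw^*$ is a proper subalgebra, because $N\cap Q^u\neq0$ vanishes on it. It is therefore contained in an ideal of codimension one. The equation of this ideal is a closed form $\omega\in\fw$ which vanishes on $\Lie G$. By \eqref{xi} it is fixed by $G$, and so $\omega\in N$.
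\end{proof}

Choose $\beta$ and $v$ depending linearly on $\omega\in H$. Replace $X$ by a smooth affine variety, generically finite over it, on which all these $\beta$ are regular. {\it The map $H\to H^1(X,\C)$, $\omega\mapsto[\beta]$, is injective.} For if $\beta=dh$, then $h+v$ is killed by the $\partial_k$ and so $\omega=d(h+v)=0$.

Let $X\to\Alb(X)$ be the universal morphism to a semi-abelian variety. Its image lies in no translate of a proper subgroup, and it induces an isomorphism on $H^1(\,\cdot\,,\C)$, see \cite{Ii}. {\it We define $A$ as the quotient of $\Alb(X)$ by the largest connected algebraic subgroup on which all classes $[\beta]$ vanish, and $a\in A(F)$ as the resulting map $X\to A$.} Then $H$ embeds in $H^1(A,\C)$, and $A=0$ if and only if $H=0$.

\section{The relations between solutions}\label{s4}

\subsection{Choosing a common differential field}

For $i=1,\dots,n$ let $\cF_i$ be a foliation of codimension $q_i$ on $X_i$. The objects attached to it get an index $i$. Let $U$ be a connected complex manifold of positive dimension, and let $\phi_i\colon U\to X_i$ be holomorphic, tangent to $\cF_i$ and with Zariski dense image. We may take $U$ to be a ball, and we let $\delta$ run through its coordinate derivations. Let $K$ be an algebraic closure of the field of meromorphic functions on $U$. Extend $\phi_i^*$, in any way, to an embedding $F_i\subset K$.

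Tangency means that $\delta=\sum_k\delta(x_{ik})\partial_{ik}$ on $F_i$. The same formula on $R_i$ extends $\delta$ to the tensor product over $K$ of the rings $K\otimes_{F_i}R_i$. Let $S$ be the quotient of this product by a maximal differential ideal. It is a domain, and it contains the constants of its field of fractions. Since $S$ has countable dimension over $K$, these constants form a field of countable dimension over $\C$, by $(*)$. So this field is $\C$. Let $L$ be an algebraic closure of the field of fractions of $S$. Its field of constants is again $\C$.

The homomorphism $R_i\to L$ and \eqref{NR} give a connection $M_i$ over $L$ and an $L$-linear map
\begin{gather*}
p_i\colon\ M_i:=L\otimes_{F_i}Q_i=L\otimes_{\C}\fc(Q_i)\longrightarrow\Omega_L .
\end{gather*}
The forms in $\fc_L:=\sum_ip_i(\fc(Q_i))$ are killed by $\iota_\delta$ and satisfy $d\fc_L\subset\Lambda^2\fc_L$. Hence they are killed by $\cL_\delta$. By $(*)$ their $L$-span in $\Omega_L$ is $M:=L\otimes_{\C}\fc_L$. Formula \eqref{nabla} now defines a flat connection on $M$. Pull-back commutes with $d$, so {\it each $p_i\colon M_i\to M$ is a morphism of connections}.

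\begin{Observation}\label{injective}
The induced maps $\overline M_i\to\overline M$ are injective.
\end{Observation}

\begin{proof}
The kernel of $p_i$ is a subconnection of $M_i$, so it is defined over $F_i$. By Observation~\ref{descent} it equals $L\otimes\fv$ with $d\fv\subset\Lambda^2\fv$. For $\eta\in\fv$ one gets $\nabla\eta\in p_i(\fv)\otimes\fv=0$ in $\Omega_L\otimes M_i$. Thus the kernel is trivial and lies in $M_i^u$. Then $p_i^{-1}(M^u)/M_i^u$ is a subquotient of $M^u$. If it were nonzero, it would give a nonzero horizontal element of $\overline M_i$.
\end{proof}

\subsection{The two cases}

Let $Z\subset\prod X_i$ be the Zariski closure of the image of $\phi=(\phi_1,\dots,\phi_n)$, and let $r$ be the generic rank of $\phi$. The forms in $L\otimes\Omega_{\C(Z)}$ which vanish on all $\delta$ make up a space of dimension $\dim Z-r$, and this space contains every $N_i$. Suppose that $\dim Z<r+\sum q_i$. Then there is a relation
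\begin{gather}\label{relation}
\sum_ip_i(\nu_i)=0\qquad\text{with}\quad\nu_i\in L\otimes N_i,\ \text{not all zero}.
\end{gather}

{\it First case: $\nu_i\in M_i^u$ for all $i$.} Then $\nu_i\in L\otimes(N_i\cap Q_i^u)$. The element $(\nu_1,\dots,\nu_n)$ generates a nonzero unipotent subconnection of $\bigoplus L\otimes W_i$, on which $\sum p_i$ vanishes. This subconnection has a nonzero horizontal element $(\omega_1,\dots,\omega_n)$, and $\omega_i\in H_i$. Write $\omega_i=\beta_i+dv_i$ as in Observation~\ref{closed}. We obtain $\sum\beta_i=dh$ for some $h\in L$.

Choose a smooth affine variety $Z'$ with function field $\C(Z)(h)$, which maps to every $X_i$ and on which $h$ is regular. The class $\sum[\beta_i]\in H^1(\prod A_i,\C)$ is nonzero, and its pull-back to $Z'$ is zero. So $\Alb(Z')\to\prod A_i$ is not injective on $H^1$, and hence it is not surjective. The image of $Z$ therefore lies in a translate of a proper algebraic subgroup.

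{\it Second case: $\nu_i\notin M_i^u$ for some $i$.} By Observation~\ref{injective} the $\overline M_i$ are subconnections of $\overline M$, and by \eqref{relation} their sum is not direct. By Observation~\ref{two} some nonzero connection embeds in both $\overline M_i$ and $\overline M_j$, with $i\neq j$. We may take it to be pure. Its smallest field of definition is a base of $\cF_i$ and also a base of $\cF_j$. This completes the proof of the following result.

\begin{Theorem}\label{main}
Let $\cF_i$ be an algebraic foliation of codimension $q_i$ on $X_i$, for $i=1,\dots,n$. Let $\phi_i\colon U\to X_i$ be holomorphic, tangent to $\cF_i$ and with Zariski dense image. Let $Z$ be the Zariski closure of the image of $\phi=(\phi_1,\dots,\phi_n)$. Then
\begin{gather*}
\dim Z\ \geq\ \rank\phi+q_1+\dots+q_n,
\end{gather*}
unless one of the following holds.
\begin{enumerate}\itemsep=0pt
\item[{\rm (A)}] The point $(a_1,\dots,a_n)\in\prod A_i(K)$ lies in a constant translate of a proper algebraic subgroup of $\prod A_i$.
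\item[{\rm (B)}] For some $i\neq j$, a base of $\cF_i$ and a base of $\cF_j$ are the same subfield of $K$, and over this field $\overline Q_i$ and $\overline Q_j$ have a nonzero subconnection in common.
\end{enumerate}
\end{Theorem}

The statement in the introduction is the case $\phi_i=(t_i,f_i(t_i),f_i'(t_i),\dots)$.

\begin{Remark}
If (B) fails, then every relation \eqref{relation} belongs to the first case. So one still has $\dim Z\geq\rank\phi+\sum\dim N_i/(N_i\cap Q_i^u)$.

If (B) holds, then there is a relation involving only the factors $i$ and $j$. To see this, take a basis of the common subconnection which is killed by all $\nabla_\delta$. The matrix of $\nabla$ on this basis is nonzero, and its entries lie in $p_i(\fc(Q_i))\cap p_j(\fc(Q_j))$. So the two systems of forms become dependent once the solutions of the linear equations $P_r$ are adjoined.
\end{Remark}

The next result says what happens to one chosen factor.

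\begin{Theorem}\label{one}
Suppose that $\nu_1\notin M_1^u$ in a relation \eqref{relation}. Then some base of $\cF_1$ is contained in $B(Q_j)\subset F_j$ for some $j\neq1$.
\end{Theorem}

\begin{proof}
Choose a minimal set $J\subset\{2,\dots,n\}$ such that $V=\overline M_1\cap\sum_{j\in J}\overline M_j$ is nonzero, and take $j\in J$. Then $V$ embeds in $\sum_{l\in J}\overline M_l\big/\sum_{l\in J\setminus\{j\}}\overline M_l$, which is a quotient of $M_j$. So $V$ is defined over $B(Q_j)$, and so is any pure subconnection of $V$.
\end{proof}

\subsection{Addition theorems and uniformity}

We say that $f$ has an {\it addition theorem in the wide sense} if \eqref{AS} fails for $f_1=\dots=f_n=f$ and some arguments with $dt_i\wedge dt_j\neq0$ for all $i\neq j$. An algebraic relation between $f(u)$, $f(v)$ and $f(u+v)$, with $f$ transcendental, is an example. The five term relation of the dilogarithm is another.

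\begin{Corollary}\label{addition}
A differentially algebraic function $f$ has an addition theorem in the wide sense if and only if $N$ contains a nonzero closed form, that is, if and only if the equation of $f$ has a nonconstant abelian integral as first integral.
\end{Corollary}

\begin{proof}
If $dt_i\wedge dt_j\neq0$, then $F_i\cap F_j=\C$ and (B) is impossible. So an addition theorem implies $A\neq0$, and Observation~\ref{closed} gives the closed form.

For the converse we imitate Abel's theorem. Let $\omega\in N$ be closed and nonzero, and take $X$ smooth and affine with $\omega$ regular on it. The invariant forms on the universal vector extension of $\Alb(X)$ represent all of $H^1(X,\C)$, and exact forms come from $\mathbb{G}_a$. Hence $\omega=\psi^*\omega_J$ for a morphism $\psi$ from $X$ to a connected commutative algebraic group $J$ and an invariant form $\omega_J$ (see also \cite{FW}). After shrinking $J$, the set $\psi(X)$ lies in no translate of a proper subgroup.

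Let $\gamma(t)\in X$ be a local lift of the graph of $f$. The vectors $(\psi\gamma)'(t)\in\Lie J$ are killed by $\omega_J$, so they span a space of dimension $e<\dim J$. Take $n=\dim J+2$ and a general point $(t_1^0,\dots,t_n^0)$. Any $n-2$ of the vectors $(\psi\gamma)'(t_i^0)$ span this space. The sum map $X^n\to J$ is dominant and the graph of $f$ is Zariski dense, so the sum map is submersive at $(\gamma(t_i^0))_i$.

Let $U$ be the level set of $\sum\psi(\gamma(t_i))$ near the chosen point. It is smooth of dimension $n-e$, and $dt_i\wedge dt_j\neq0$ on it for $i\neq j$. Its image in $X^n$ lies in a variety of dimension $n(q+1)-\dim J<nq+(n-e)$.
\end{proof}

Each base is the algebraic closure of the function field of a projective variety $Y$. We fix these varieties and projective embeddings, and we take $X_i$ such that it maps to all of them. Then (B) implies that the image of $U$ is dense in a generically finite correspondence between two of the $Y$. For semi-abelian varieties the following uniformity is known as the weak Zilber--Pink theorem, see \cite{Ki}.

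\begin{Corollary}\label{uniform}
Let $T\subset\prod X_i$ be an algebraic subvariety. There are finitely many proper subgroups of $\prod A_i$ and an integer $d$ with the following property. Every $\phi$ as in Theorem~\ref{main}, with image in $T$ and $\rank\phi>\dim T-\sum q_i$, maps into a translate of one of these subgroups, or into a correspondence of degree $\leq d$ between bases of two factors.
\end{Corollary}

\begin{proof}
By Noetherian induction we may assume that $T$ is irreducible and that the images of these $\phi$ are together dense in $T$. We may also discard the $\phi$ with image in a given proper closed subset. On a dense open set the $N_i$ define a regular foliation of $T$. The maps $\phi$ are tangent to it, so its leaves have dimension $>\dim T-\sum q_i$.

By \cite{Bo} there is a rational fibration of $T$ whose very general fibres are the Zariski closures of leaves. Each $\phi$ maps into a fibre, so the general fibre dominates every $X_i$. Theorem~\ref{main} thus applies to a dense leaf of a very general fibre. There are countably many subgroups and degrees, and each imposes a constructible condition on the fibre. Hence one of these conditions holds for all fibres over a dense open set.
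\end{proof}

\section{Computing the bases}\label{s5}

From now on the leaves are curves and $\partial$ is the derivation.

\subsection{Closed forms and linear equations}\label{s51}

{\it The exponential function.} If $N$ is spanned by closed forms, then $Q=N$ is trivial and there is no base. For $y=e^t$ the form is $dy/y-dt$, so $A=\mathbb{G}_m$ and $a=y$. Theorem~\ref{main} becomes the theorem of Ax.

{\it The dilogarithm.} Put $f={\rm Li}_2(t)$, $\ell=-\log(1-t)$ and $\lambda=\log t$. Then $N$ is spanned by $\alpha=d\ell-dt/(1-t)$ and $\nu=df-\ell\,dt/t$. The invariant forms are spanned by $\alpha$, $\alpha'=d\lambda-dt/t$ and $\eta=\nu-\lambda\alpha$, with $d\eta=\alpha\wedge\alpha'$. So $Q$ is unipotent and there is no base. Further $A=\mathbb{G}_m^2$ and $a=(t,1-t)$. The five term relation falls under (A).

{\it Linear equations.} Let $Y$ be a fundamental matrix of $Y'=CY$, with $C$ algebraic over $\C(t)$, and let $F$ be the algebraic closure of $\C(t,Y)$. The entries of $\theta=Y^{-1}(dY-CY\,dt)$ span $N$, and $d\theta=-\theta\wedge\theta$. Hence they are invariant, $Q=N$ and $\nabla_D\theta=-[\theta(D),\theta]$. For $\Theta=Y\theta Y^{-1}$ this reads
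\begin{gather*}
\nabla_D\Theta=D(t)\,[C,\Theta].
\end{gather*}
So $Q$ is a quotient of the system $\Theta'=[C,\Theta]$, and $B(Q)\subset\overline{\C(t)}$. Whatever the Galois group is, the only possible base is $\overline{\C(t)}$.

The foliation of the modular function is of this kind, with $j$ as independent variable and the Picard--Fuchs equation as linear system. Here $Q$ is its symmetric square, which is irreducible, and so $A=0$. In case (B) two families of elliptic curves over one algebraic curve have isomorphic symmetric squares. After a finite covering their local systems are isomorphic, and the families are isogenous \cite[Section~4.4]{De}. We recover the theorem of \cite{PT}.

\subsection{Irreducible nonlinear equations}

Put $\fg=\fc(Q)^*$ and let $\fh\subset\fg$ be the annihilator of $\fc\cap RN$. Since $N$ is integrable, $\fh$ is a subalgebra of codimension $q$. It contains the image of $\Lie G$. By Observation~\ref{descent}, the closed ideals of $\fg$ correspond to the subconnections of $Q$. As $N$ generates $Q$, the subalgebra $\fh$ contains no nonzero ideal. Thus $\fg$ is a transitive Lie algebra of formal vector fields in $q$ variables.

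We use Cartan's classification \cite{GQS}. If $\fg$ has infinite dimension and $\fh$ acts irreducibly on $\fg/\fh$, then $\fg$ consists of all vector fields, or of those preserving a volume form or a symplectic form, possibly up to a constant factor. In each case a nonzero closed ideal has codimension at most one.

\begin{Observation}\label{primitive}
Suppose that the differential module $N$ is irreducible and that $Q$ has infinite dimension. Then $N\cap Q^u=0$, $A=0$, and $F$ is the only base.
\end{Observation}

\begin{proof}
The connected group $G$ acts irreducibly on $\fg/\fh$, so the classification applies. A proper subconnection of $Q$ has dimension at most one, and it is trivial by Observation~\ref{descent}. Hence $\overline Q$ is simple and there is exactly one base $B$. The submodule $N\cap Q^u$ of $N$ is proper, so it is zero and $A=0$.

Filter $Q$ by the number of derivatives applied to $N$. The operator $\nabla_\partial$ preserves $N$ and hence the filtration. So ${\rm gr}\,Q$ is a module over $\Sym N^*$, where $N^*=\Der(F)/F\partial$, and it is generated in degree zero. Its annihilator is a differential ideal, and so is the radical. The degree one part $I$ of this radical is a differential submodule of $N^*$. It is proper because $Q$ has infinite dimension. Hence $I=0$.

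Let $D\in\Der(F/B)$ and $\nu\in N$. Since $\overline Q$ is defined over $B$ and $\dim Q^u\leq1$, the elements $\nabla_D^k\nu$ span a space of finite dimension. So the class of $D$ lies in $I$, which means $D\in F\partial$. But $\partial$ does not kill $B\neq\C$. Therefore $D=0$ and $B=F$.
\end{proof}

For two such equations, (B) says that $F_i=F_j$. The two foliations then agree, because both are tangent to $U$. So the equations are transformed into one another by an algebraic change of all variables.

{\it First order equations.} For $q=1$, Lie's classification leaves four possibilities for $\fg$: translations, the affine algebra, $\mathfrak{sl}_2$, or all formal vector fields. The first means that the equation has an algebraic integrating factor. In the other three cases $A=0$ and $\overline Q$ is simple, so there is exactly one base. For example, for $y'=y+1/t$ the connection $\overline Q$ has rank one and connection form $dt$. Its solutions satisfy \eqref{AS} unless some difference $t_i-t_j$ is constant.

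{\it Implicit functions.} Let $g_1,\dots,g_k$ be differentially algebraic. A function $y(t)$ is {\it implicitly defined} by them if there are holomorphic functions $u_1=y,u_2,\dots,u_k$ of $t$ which satisfy $k$ equations
\begin{gather*}
\Phi_l(t,u):=\Pi_l\big(t,u_1,\dots,u_k,g_1(u_1),\dots,g_k(u_k)\big)=0 .
\end{gather*}
Here the $\Pi_l$ are polynomials, $g_j$ is holomorphic at the values of $u_j$, and $\det(\partial\Phi_l/\partial u_j)$ does not vanish identically along $u(t)$. With repetitions among the $g_j$, this covers any finite sequence of compositions, inversions and algebraic operations.

\begin{Corollary}\label{implicit}
Let $y$ have order $q$ and satisfy the hypotheses of Observation~\ref{primitive}. If $y$ is implicitly defined by $g_1,\dots,g_k$, then some $g_j$ has order at least $q$ and satisfies no linear differential equation over $\C(t)$.
\end{Corollary}

\begin{proof}
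For each nonconstant $u_j$ let $F_j\subset K$ be the field of $g_j$, evaluated at $u_j$. If $g_j$ satisfies a linear equation, take instead the field of a fundamental matrix. Let $E$ be the algebraic closure of the field generated by $t$ and the $F_j$. Implicit differentiation shows that $E$ is stable under $d/dt$, so it contains the field $F$ of $y$.

Modulo $\sum EN_j$, the space $\Omega_E$ is spanned by $dt$ and the $du_j$. By the Jacobian condition it is spanned by $dt$ alone. So $\sum EN_j$ consists of all forms vanishing on $d/dt$, and it contains the space $N$ of $y$. Theorem~\ref{one} gives $F\subset B(Q_j)\subset F_j$ for some $j$. Now $F$ has transcendence degree $q+1\geq2$, while in the linear case $B(Q_j)$ has transcendence degree at most one.
\end{proof}

\subsection{The Painlev\'e equations}\label{s53}

The Galois groupoid of a vector field is the smallest algebraic Lie groupoid containing its flow \cite{Ma}. It preserves every algebraic differential condition that the flow preserves. For a Painlev\'e equation it is known to induce all area preserving transformations of the initial conditions in the following cases:
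\begin{itemize}\itemsep=0pt
\item ${\rm P}_{\rm I}$, by Casale \cite{Ca};
\item ${\rm P}_{\rm VI}$ outside the Picard parameters, by Cantat and Loray \cite{CL};
\item very general parameters in each of the six families, by Casale and Davy \cite{CD}.
\end{itemize}
The last case covers very general ${\rm degP}_{\rm V}$, through the equivalence with ${\rm P}_{\rm III}(D_6)$ recalled in \cite{APT}.

{\it In these cases Observation~\ref{primitive} applies.} A proper nonzero submodule of $N$ would give a finite invariant set of algebraic line fields. A local solution of $Q$ is determined by its restriction to $N$, and it is a vector field on the space of initial conditions, since $\nabla_\partial=\cL_\partial$. If $Q$ had finite dimension, these solutions would form a nonzero finite-dimensional space of vector fields, defined by algebraic equations and preserved by the flow. The area preserving transformations preserve neither structure, even up to finitely many branches.

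Let $y$ be a solution of such an equation with $t$, $y$, $y'$ algebraically independent. By Theorem~\ref{one}, $y(t_1)$ can take part in a relation \eqref{relation} with arbitrary functions $f_j(t_j)$ only if $t_1$, $y(t_1)$ and $y'(t_1)$ are algebraic over the field of a single $f_j(t_j)$. By Corollary~\ref{implicit}, $y$ is not implicitly defined by solutions of linear and first order equations. The same then holds with elliptic and modular functions allowed, as these are implicitly defined by solutions of linear equations.

{\it For ${\rm degP}_{\rm V}(\theta_0,\theta_1)$ with arbitrary $\theta_0,\theta_1\notin\mathbb{Z}$, the equality $A=0$ can be read from the moduli space} $\mathcal{M}(\theta_0,\theta_1)$ of \cite{APT}. It is shown there that its fibres over the $t$-line are simply connected and biholomorphic to an affine cubic surface. So they contain no compact curve. Therefore the foliation has no invariant divisor \cite{ST,UW}, and the regular functions on a fibre are constant \cite{STT}.

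Let $\omega\in N$ be closed. It is preserved by the flow, so its branch divisor and polar divisor are invariant and thus empty. On each fibre its branches are then single valued and regular, hence exact, hence zero. So $\omega=0$. By Corollary~\ref{addition}, no transcendental solution of these equations has an addition theorem in the wide sense.

\end{document}
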